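# Approximating Edit Distance in Logarithmic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that approximates the edit distance of two strings of length $n$ within a factor $1+\epsilon$ using $O(\log n)$ bits of work space. This holds for every fixed $\epsilon>0$, and even for $\epsilon=(\log n)^{-1/30}$. The algorithm runs in polynomial time, outputs an alignment, and handles any metric on the letters with polynomially bounded integer costs. The space bound is optimal up to a constant factor. The best previous bounds were $O(\log^2 n)$ bits in quasi-polynomial time [Sav70], and $O(\log^4 n/\log\log n)$ bits in polynomial time [CJLZ20].

Our algorithm is a recursion of dynamic programs, all of which work in the same piece of memory at the same time. For this, each program must have fewer than $\log n$ states, which is too few to cover the possible shifts at the required precision. We show that a coarse program can nearly always locate the shifts at which precision is needed.

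## 1 Introduction

The edit distance $\mathsf{ed}(u,v)$ of two strings is the least number of insertions, deletions and substitutions of letters that turn $u$ into $v$. For strings of length $n$, the textbook dynamic program computes it in quadratic time with a linear number of memory words, and Hirschberg [Hir75] showed how to recover an alignment within the same bounds.

It is a basic question how much of this memory is needed. Edit distance is a shortest path problem in a grid, so Savitch's recursion [Sav70] solves it with $O(\log^2 n)$ bits, in time $n^{O(\log n)}$. In polynomial time, the exact algorithm of Kiyomi, Horiyama and Otachi [KHO21] uses $n/2^{\Theta(\sqrt{\log n})}$ bits.

Cheng, Jin, Li and Zheng [CJLZ20] (see also [CFH+21]) proposed approximating edit distance in small space as a step towards the general comparison of deterministic and nondeterministic logarithmic space. They obtained a $(1+o(1))$-approximation in polynomial time with $O(\log^4 n/\log\log n)$ bits. This leaves open whether edit distance can be approximated in logarithmic space. To our knowledge, no $o(\log^2 n)$ bound has been published for any constant factor, whatever the running time.

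**Our main result** is an approximation scheme in logarithmic space.

**Theorem 1.1.** *There is a deterministic algorithm that, given strings $u,v$ of length at most $n$ and $\epsilon\in(0,1]$, outputs an alignment of cost at most $(1+\epsilon)\,\mathsf{ed}(u,v)$, together with its cost. It uses $O(\log n+\epsilon^{-30})$ bits of work space and $(n/\epsilon)^{O(1)}$ time.*

Any finite approximation factor suffices to decide whether $u=v$. By the usual crossing-sequence argument, this takes $\Omega(\log n)$ space. Hence the bound is tight for all $\epsilon\ge(\log n)^{-1/30}$. We have not optimized the exponents, and the exponent of the running time is large.

The proof also handles weights. Suppose that inserting or deleting a letter $p$ costs $g(p)$, and that aligning $p$ with $p'$ costs $s(p,p')$.

**Theorem 1.2.** *Theorem 1.1 holds for weighted edit distance whenever $g$ and $s$ are given as tables of nonnegative integers bounded by $n^{O(1)}$, and $|g(p)-g(p')|\le s(p,p')$ for all letters $p,p'$.*

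The condition holds for all metric costs. It also holds for arbitrary substitution costs when $g$ is constant.

For example, take $g=1$, and let $s$ be $0$ on equal letters and $2$ otherwise. If the longest common subsequence has length $k$, we find a common subsequence of length at least $k-\frac\epsilon2(|u|+|v|-2k)$. We do not obtain a multiplicative approximation of $k$ in general.

Section 2 fixes notation and Section 3 outlines the ideas. Section 4 gives the algorithm and derives both theorems from three guarantees, which the remaining sections prove.

### 1.1 Related work

Most work on approximating edit distance concerns time. Constant factors are achievable in truly subquadratic time [CDG+18] and in time $n^{1+\epsilon}$ [AN20]. More recently, $(1+\epsilon)$-approximations were obtained in time $n^2/2^{\log^{\Omega(1)}n}$ [MR26] and $n^{1+o(1)}$ [Ope26]. These algorithms are randomized. In logarithmic space, the randomized streaming algorithm of [CGK16] has approximation factor $O(\mathsf{ed}(u,v))$.

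We use tools from catalytic computation [BCK+14], in which an algorithm borrows memory that is already full and must restore it. Cook and Pyne [CP25] gave a simple catalytic algorithm for reachability. Chmel et al. [CDK+26] compute edit distance exactly with $O(\log n)$ free bits and $n/2^{\Omega(\sqrt{\log n})}$ borrowed bits. Our theorems concern ordinary space, so all memory is counted. Sharing memory among the levels of a recursion to save ordinary space goes back to Ben-Or and Cleve [BC92], and is central to the tree evaluation algorithm of Cook and Mertz [CM24].

Section 3 says which ingredients come from earlier work. All of them are proved here in the form we need.

## 2 Preliminaries: Setup and Notations

Our model is a deterministic Turing machine with a read-only input tape and a write-only output tape. Letters have $O(\log n)$ bits. We assume that $n\ge2$ and that $1/\epsilon$ is an integer. Logarithms are binary.

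An *alignment* is a set of index pairs $(i,j)$ that increase strictly in both coordinates. It pays $s(u_i,v_j)$ for each pair and $g$ for each unpaired letter. The least cost of an alignment is $\mathsf{ed}(u,v)$.

### 2.1 Trajectories

We work with an abstract form of the problem. An *instance* consists of integers $a_0,b_0$ and *step costs* $c_1,\dots,c_m:\mathbb Z^2\to\mathbb Z_{\ge0}$, where $1\le m\le n$. We require:

- **(C1)** $c_i(x,y)\ge|x-y|$.
- **(C2)** $c_i$ is $1$-Lipschitz in each argument.
- **(C3)** $|a_0|$, $|b_0|$ and $c_i(0,0)$ are at most $n^{O(1)}$, and $c_i(x,y)$ is computable in space $O(\log(n+|x|+|y|))$.

A *trajectory* is a sequence of integer *states* $w_0=a_0,w_1,\dots,w_m=b_0$. Its cost is $\sum_i c_i(w_{i-1},w_i)$. For unit-cost edit distance, $w_i$ is the shift between the two strings after $i$ letters of $u$.

### 2.2 Intervals, queries and chains

Let $M$ be the least power of two with
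$$M\ge\max\{128,\ 6/\epsilon,\ (\log n)^{1/30}\},$$
and let $h=\lceil\log_M n\rceil$. Then $h\le M^{30}$ and $M^h\le nM$. Pad the instance to $M^h$ steps with the step cost $|x-y|$.

The *intervals* are the nodes of the complete $M$-ary tree on these steps. An interval $J$ of *height* $t$ has $M^t$ steps. If $t\ge1$, its children are $J_1,\dots,J_M$.

A *query* is a triple $q=(J,a,b)$ with *endpoints* $a,b\in\mathbb Z$. Its height is that of $J$. Its *distance* $D(q)$ is the least cost of going from state $a$ to state $b$ through the steps of $J$. By (C1) and (C2), $D$ is $1$-Lipschitz in each endpoint, and
$$|a-b|\le D(q)\le U(q):=1+|a|+|b|+\sum_{i=1}^m c_i(0,0).$$

A *chain* for a query of positive height is a sequence of integer *points* $(x_1,y_1,\dots,x_M,y_M)$. We put $y_0=a$ and $x_{M+1}=b$, but do not count these two as points. For a function $F$ on queries, the *$F$-cost* of the chain is
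$$\sum_{i=1}^M F(J_i,x_i,y_i)+\sum_{i=0}^M|y_i-x_{i+1}|.$$
The terms of the second sum are *jumps*. We say that $y_i$ and $x_{i+1}$ lie at *cut $i$*. The cost of a prefix of a chain is the sum of the terms up to its last point. Since $D$ is $1$-Lipschitz, $D(q)$ is the least $D$-cost of a chain.

Each point occurs in one value of $F$ and one jump. This gives the following.

**Fact 2.1.** *Suppose $F$ is $k$-Lipschitz in each endpoint. If every point of a chain moves by at most $r$, then the $F$-cost of the chain, and of each prefix, changes by at most $2M(k+1)r$.*

### 2.3 Parameters and grids

A *scale* is a number $T\in\{1,2,4,\dots\}$, which serves as a guess for the distance. We use the following notation.

| Notation | Definition | Role |
|---|---|---|
| $\eta$ | $M^{-1}$ | keeps slopes away from $\pm1$ |
| $\beta$ | $M^{-8}$ | tolerance for straightness |
| $\lambda$ | $M^{-31}$ | loss allowed per level |
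| fine grid | multiples of $\max\{1,M^{-33}T\}$ | precise positions |
| coarse grid | multiples of $\max\{1,M^{-26}T\}$ | rough positions |
| $\mu$ | $M^{-42}T$ | unit for stored costs |
| $\varphi_T(d)$ | $d+\lambda\max\{0,d-T\}$ | penalizes scales that are too small |

The coarse grid is contained in the fine grid. The fine grid at scale $2T$ is contained in the one at scale $T$. Rounding an integer down to the fine or coarse grid moves it by at most $M^{-33}T$ or $M^{-26}T$, respectively. The function $\varphi_T$ is increasing and $(1+\lambda)$-Lipschitz.

## 3 Technical Overview

### 3.1 Prior work and main obstacles

The recursion of [CJLZ20], which builds on [HSS19], can be described as follows. Split the interval into $M$ parts and guess the distance $T$. Restrict the state at each cut to a grid in a window of width $O(T)$. Then run a dynamic program on these grids, obtaining each edge weight by a recursive call.

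There are $h$ levels. To use $O(\log n)$ bits in total, we can spend only $O(\log M)$ bits on each. This is enough to describe a child query relative to its parent, but not to hold a dynamic programming table.

Catalytic computation suggests a remedy. Shortest paths in a small acyclic graph can be computed with a few private counters and one borrowed register per vertex [CP25, CDK+26]. Every call restores the registers, so all levels can borrow the same ones. We would then pay for a single table.

However, even one table is too large. Each level may lose only an $\epsilon/h$ fraction of the distance, and this loss is shared among $M$ cuts. So each cut needs about $Mh/\epsilon$ grid points, which already exceeds $\log n$.

One could hope to keep only the grid points near the straight line between the endpoints. Indeed, Mao and Rubinstein [MR26] exploit the fact that an alignment is close to straight at most scales. For us, the deviation must be small compared with the *cost* of the interval, which may be far below its length. This can fail at every scale.

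> **A running example.** Suppose that an optimal alignment makes $n^{0.9}$ edits. In each interval, one half receives a third of the edits and the other half receives two thirds. Nine tenths of the edits in every interval are insertions, and the rest are deletions. The shift then follows an irregular staircase. On every interval, its deviation from a straight line is a constant fraction of the cost.

### 3.2 Our high-level approach

**Straightness as a function of cost.** In the example, the shift is $0.8$ times the cost paid so far. Call a chain *straight* if its state is always close to $a+\sigma p$, where $p$ is the cost paid so far and $\sigma$ is a fixed slope. A quadratic potential shows that the chains that are not straight have total cost $O(\beta^{-2})$ times the distance, summed over *all* levels. This bound does not depend on $h$. We can therefore handle these chains on the coarse grid, which fits in memory.

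**Locating a straight chain.** On an optimal chain, the cost paid up to state $z$ at cut $i$ is the distance $f_i(z)$ from the start to that state. So a straight optimal chain nearly solves
$$z=a+\sigma f_i(z).$$
The function $f_i$ is $1$-Lipschitz. If $|\sigma|$ is bounded away from $1$, the right side is a contraction, and all approximate solutions lie close together. We guess $\sigma$, estimate $f_i$ on the coarse grid, and keep only the fine grid points near the solution. We call these points a *tube*. A tube also fits in memory.

To keep $|\sigma|$ away from $1$, we never report a distance below $(1+\eta)|a-b|$. This loses a factor $1+\eta$ once, and the loss does not compound over the levels.

**A reference distance.** The tube has relative width $M^{-6}$, while our estimates may differ from the true distances by a fraction of order $M^{-1}$. So we cannot locate a truly optimal chain well enough. We instead compare the algorithm with a reference distance $W$, defined by a recursion on the entire fine grid. We show that $W$ is within a factor $1+O(M^{-1})$ of $D$, and that the algorithm is within the much smaller factor $1+M^{-8}$ of $W$. Thus it can locate the optimal chains of $W$.

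As in [AN20], the proxy distance at each level must itself be stable under shifts of the endpoints. Being close to the true distance is not enough. The soft penalty $\varphi_T$ selects a suitable scale while keeping $W$ Lipschitz.

## 4 Top Level Algorithm

We define an estimate $A(q)$ for every query by induction on the height. This section specifies the values. Section 7 explains how to compute them in small space.

Fix a query $q=(J,a,b)$ of positive height and a scale $T$.

- The *rounded cost* of a chain or prefix is obtained from its $A$-cost by rounding each term up to a multiple of $\mu$. Any term above $4T$ is replaced by $\infty$.
- The *coarse window* $C$ is the set of coarse grid points in $[a-3T,a+3T]$.
- For $1\le i\le M$ and $y\in C$, let $r_i(y)$ be the least rounded cost of a prefix $(x_1,y_1,\dots,x_i,y_i)$ with all points in $C$ and $y_i=y$. Define
$$f_0(z)=|a-z|,\qquad f_i(z)=\min_{y\in C}\big(r_i(y)+|y-z|\big).$$

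Each $f_i$ is either $1$-Lipschitz or identically infinite.

**Algorithm 1: the estimate $A(J,a,b)$.**

1. If $J$ is the single step $i$, return $(1+\eta)c_i(a,b)$.
2. For each scale $T\le4U(q)$:
   1. *Coarse pass.* Compute the least rounded cost of a chain with all points in $C$.
   2. *Tube passes.* If that cost is finite, do the following for each multiple $\tau$ of $\beta$ with $|\tau|\le1-\eta/2$.
      - For $0\le i\le M$, let the *center* $z_i$ be the least $z\in C$ that minimizes $|z-a-\tau f_i(z)|$.
      - Let $Z_i$ be the set of fine grid points within $M^{-6}T$ of $z_i$.
      - Compute the least rounded cost of a chain whose points at each cut $i$ lie in $Z_i$.
   3. Let $e_T$ be the least cost found at this scale.
3. Return $\max\{(1+\eta)|a-b|,\ \min_T\varphi_T(e_T)\}$.

### 4.1 Main guarantees

Let $q_0$ be the query formed by the root interval and the endpoints $a_0,b_0$.

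**Theorem 4.1** (correctness; Sections 5 and 6). *Every query satisfies $D(q)\le A(q)\le(1+\epsilon)D(q)$.*

**Theorem 4.2** (space; Sections 7 and 9). *We can compute $A(q_0)$, and output from left to right a trajectory of cost at most $A(q_0)$, using $O(\log n+M^{30})$ bits and $(nM)^{O(1)}$ time.*

**Lemma 4.3** (reduction; Section 8). *Under the hypotheses of Theorem 1.2, if $u$ is nonempty, there is an instance satisfying (C1)–(C3) with the following properties.*

1. *Some trajectory has cost at most $\mathsf{ed}(u,v)$.*
2. *Any trajectory can be turned into an alignment of no larger cost. The conversion reads the trajectory once, and stores two states and $O(\log n)$ further bits.*

### 4.2 Proof of Theorems 1.1 and 1.2

Theorem 1.1 is a special case of Theorem 1.2. If $u$ is empty, there is only one alignment. Otherwise take the instance of Lemma 4.3. A trajectory can stay at $b_0$ for free during the padding, so $D(q_0)\le\mathsf{ed}(u,v)$.

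By Theorems 4.1 and 4.2, we can generate a trajectory of cost at most $(1+\epsilon)\mathsf{ed}(u,v)$. We pass its states to the conversion as they are produced, and add up the cost of the resulting alignment. The space and time bounds follow from $M^{30}=O(\log n+\epsilon^{-30})$. ∎

## 5 Correctness Analysis

### 5.1 The reference distance and three key lemmas

**Definition 5.1** (reference distance). For a single step $i$, let $W(q)=(1+\eta)c_i(a,b)$. For a query of positive height, let $d_T$ be the least $W$-cost of a chain on the fine grid of scale $T$, and set
$$W(q)=\max\Big\{(1+\eta)|a-b|,\ \min_T\varphi_T(d_T)\Big\}.$$
Here $T$ ranges over all scales. The least minimizer is the *canonical scale* of $q$. We fix a chain attaining $d_T$ at that scale and call it the *canonical chain*.

**Lemma 5.2.** *The minima in Definition 5.1 are attained. For a query $q$ of height $t$:*

1. *$D(q)\le W(q)\le(1+\eta)(1+\lambda)^tD(q)\le2D(q)$, and $W(q)\ge(1+\eta)|a-b|$.*
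2. *$W$ is $2$-Lipschitz in each endpoint.*
3. *If $t\ge1$ and $W(q)>0$, the canonical scale $T$ and the cost $d=d_T$ satisfy*
$$T/2\le d\le2T,\qquad d\le W(q)\le2d.$$

In the last case $T\le4D(q)\le4U(q)$, so Algorithm 1 tries the canonical scale.

Next we measure how far the canonical chain is from straight. Suppose $q$ has positive height and $W(q)>0$. Let $q_i=(J_i,x_i,y_i)$ be the queries of its canonical chain, and define
$$\sigma=\frac{b-a}{W(q)},\qquad \ell=W(q)-\sum_iW(q_i),\qquad \operatorname{bend}(q)=\ell+\sum_i\big|y_i-x_i-\sigma W(q_i)\big|.$$
Since $W(q)\ge d$, the jumps of the canonical chain sum to at most $\ell$. In particular $\ell\ge0$. We call $q$ *straight* if $\operatorname{bend}(q)\le\beta W(q)$.

The *potential* of any query is
$$\Psi(q)=3W(q)-\frac{(b-a)^2}{W(q)},$$
with $\Psi(q)=0$ when $W(q)=0$.

**Lemma 5.3.** *We have $0\le\Psi\le3W$, and $\Psi$ is $10$-Lipschitz in each endpoint. If $q$ has positive height and $W(q)>0$, then*
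$$\sum_i\Psi(q_i)\le\Psi(q)-\frac{\operatorname{bend}(q)^2}{W(q)}.$$

The *coarsened chain* of $q$ is obtained by rounding the points of the canonical chain down to the coarse grid of the canonical scale.

**Lemma 5.4.** *Let $q$ have height $t\ge1$ and $W(q)>0$. Suppose that $W\le A\le(1+\beta)W$ on all queries of height $t-1$. Then, at the canonical scale:*

1. *The canonical and coarsened chains have finite rounded cost, and the coarsened chain lies in $C$.*
2. *If $q$ is straight, the canonical chain lies in one of the tubes of Algorithm 1.*

We prove the three lemmas in Section 6.

### 5.2 Proof of Theorem 4.1 from the key lemmas

Define
$$E_t=\frac\beta8\,\Psi+tM^{-40}\,W,\qquad \kappa_t=(1+\lambda)^t.$$
For $t\le h\le M^{30}$, Lemmas 5.2 and 5.3 show that $E_t\le\beta W/2$ and that $E_t$ is $\frac12$-Lipschitz in each endpoint. Also $1\le\kappa_t\le e^{1/M}\le2$.

We prove by induction that every query of height $t$ satisfies
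$$W\le A\le W+\kappa_tE_t.\tag{1}$$
This implies $A\le(1+\beta)W$. With Lemma 5.2, it gives the theorem:
$$D\le A\le(1+\beta)(1+\eta)(1+\lambda)^hD\le e^{3/M}D\le(1+\epsilon)D.$$

At height $0$ we have $A=W$. Now let $q$ have height $t\ge1$.

**Lower bound.** Every chain examined at scale $T$ lies on the fine grid. By induction, its rounded cost is at least its $W$-cost. Hence $e_T\ge d_T$ for every scale tried, and $A(q)\ge W(q)$.

**Upper bound.** Suppose first that $W(q)=0$. Then $D(q)=0$, so $a=b$ and the constant chain at $a$ has $D$-cost zero. Its $A$-cost is zero by induction. The coarse pass at scale $1$ examines this chain, so $A(q)=0$.

Otherwise, let $T$ be the canonical scale and let $d=d_T$. Put $F=W+\kappa_{t-1}E_{t-1}$. At height $t-1$, this function is $3$-Lipschitz and bounds $A$ from above. Since $\sum_iW(q_i)\le W(q)$, Lemma 5.3 bounds the $F$-cost of the canonical chain by
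$$d+\kappa_{t-1}E_{t-1}(q)-\frac\beta8\cdot\frac{\operatorname{bend}(q)^2}{W(q)}.\tag{2}$$

We claim that the algorithm examines a chain with finite rounded cost and with $F$-cost at most $d+\kappa_{t-1}E_{t-1}(q)$. If $q$ is straight, the canonical chain qualifies by Lemma 5.4.

If $q$ is not straight, the term subtracted in (2) is at least
$$\beta^3W(q)/8\ge M^{-24}T/16.$$
By Fact 2.1, coarsening increases the $F$-cost by at most $8M^{-25}T$. This is no larger, because $M\ge128$. So the coarsened chain qualifies, again by Lemma 5.4.

Rounding the terms of the chosen chain adds at most $(2M+1)\mu\le M^{-40}W(q)$, where we used $T\le2W(q)$. Therefore $e_T\le d+\kappa_{t-1}E_t(q)$, and
$$\varphi_T(e_T)\le\varphi_T(d)+(1+\lambda)\kappa_{t-1}E_t(q)\le W(q)+\kappa_tE_t(q).$$
Since also $(1+\eta)|a-b|\le W(q)$, this proves (1). ∎

## 6 Proofs of the Key Lemmas

### 6.1 Properties of the reference distance: proof of Lemma 5.2

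We use induction on $t$. Height $0$ follows from (C1) and (C2). Throughout, $(1+\eta)(1+\lambda)^t\le e^{2/M}\le2$.

Let $t\ge1$. By induction, every point of a chain is within its $W$-cost of $a$, and so is $b$. Hence each $d_T$ is attained and $d_T\ge|a-b|$. The fine grid at scale $1$ is $\mathbb Z$, so
$$D(q)\le d_1\le(1+\eta)(1+\lambda)^{t-1}D(q).\tag{3}$$
As $D(q)$ is an integer, either $d_1=0$ or $d_1\ge1$. The sequence $d_T$ is nondecreasing in $T$, and Fact 2.1 gives
$$d_T\le d_1+6M^{-32}T=d_1+6\lambda T/M.$$

If $d_1=0$, the minimum over scales is $0$ and is attained at $T=1$. Otherwise choose the scale $T^*$ with $2d_1\le T^*<4d_1$. Then $d_{T^*}\le(1+\lambda/4)d_1\le T^*$. So there is no penalty at $T^*$, and no larger scale does better. In both cases the minimum is attained, and
$$d_1\le\min_T\varphi_T(d_T)\le(1+\lambda/4)d_1.\tag{4}$$
Part 1 follows from (3), (4) and $|a-b|\le D(q)$.

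For part 2, note that the grids do not depend on $a$ or $b$. The endpoints enter the cost of a chain only through its first and last jumps. So $d_T$ is $1$-Lipschitz in each endpoint, and $\varphi_T(d_T)$ is $(1+\lambda)$-Lipschitz. Minima and maxima of $2$-Lipschitz functions are $2$-Lipschitz.

For part 3, we have $d\ge d_1\ge1$. If $d>2T$, then $\varphi_T(d)\ge(1+\lambda/2)d_1$, contradicting (4). If $d<T/2$, then $T>1$ and $d_{T/2}\le d<T/2$. In that case
$$\varphi_{T/2}(d_{T/2})=d_{T/2}\le\varphi_T(d),$$
contradicting the choice of the least minimizer. Finally, $d\le W(q)\le2d$ follows from $|a-b|\le d$ and $d\le\varphi_T(d)\le(1+\lambda)d$. ∎

### 6.2 Bending decreases the potential: proof of Lemma 5.3

Write $\Delta=b-a$ and $W=W(q)$. Since $|\Delta|\le W$, we have $0\le\Psi\le3W$.

The function $3W-\Delta^2/W$ is continuous on the convex cone $|\Delta|\le W$. Away from the origin, its partial derivatives in $W$ and $\Delta$ are at most $4$ and $2$ in absolute value. Moving an endpoint by $1$ changes $W$ by at most $2$ and changes $\Delta$ by $1$. So $\Psi$ changes by at most $10$.

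For the inequality, write $W_i=W(q_i)$ and $\Delta_i=y_i-x_i$. If $W_i=0$ then $\Delta_i=0$, and we omit such indices from the sums. The jumps sum to at most $\ell$, so $|\Delta-\sum_i\Delta_i|\le\ell$. Using $|\sigma|\le1$ and $\sum_iW_i\le W$, we get
$$
\begin{aligned}
S:=\sum_i\frac{(\Delta_i-\sigma W_i)^2}{W_i}
&=\sum_i\frac{\Delta_i^2}{W_i}-2\sigma\sum_i\Delta_i+\sigma^2\sum_iW_i\\
&\le\sum_i\frac{\Delta_i^2}{W_i}-2\sigma\Delta+2\ell+\sigma^2W\\
&=\sum_i\frac{\Delta_i^2}{W_i}-\frac{\Delta^2}{W}+2\ell.
\end{aligned}
$$
Since $\ell=W-\sum_iW_i$, this says that $\ell+S\le\Psi(q)-\sum_i\Psi(q_i)$. By Cauchy–Schwarz,
$$\operatorname{bend}(q)^2\le\Big(\ell+\sum_iW_i\Big)(\ell+S)=W(\ell+S).$$
The two inequalities together give the lemma. ∎

### 6.3 Straight chains lie in a tube: proof of Lemma 5.4

Let $T$ be the canonical scale and let $d=d_T\le2T$.

**Part 1.** Every point of the canonical chain is within $d$ of $a$, so its coarse rounding lies in $C$. By the hypothesis and Fact 2.1, both chains have $A$-cost at most
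$$(1+\beta)(d+6M^{-25}T)\le3T.$$
So none of their terms is replaced by $\infty$. In particular, all $f_i$ are finite and the tube passes are run.

**Part 2.** We have $|\sigma|\le1/(1+\eta)\le1-\eta/2$. Round $\sigma$ towards zero to a multiple $\tau$ of $\beta$. The algorithm tries this $\tau$.

Fix a point $z$ of the canonical chain at cut $i$. Let $p\le2T$ be the $W$-cost of the prefix ending at this point. We first show that
$$p\le f_i(z)\le p+3\beta T.\tag{5}$$
For $i=0$ we have $f_0(z)=p$, so let $i\ge1$.

The value $f_i(z)$ is at least the $W$-cost of some prefix of $i$ pairs on the fine grid, plus a jump to $z$. Suppose that this were less than $p$. Replace the first $i$ pairs of the canonical chain by that prefix. By the triangle inequality for the jump at cut $i$, the new chain costs less than $d$, which is impossible.

For the upper bound, take the first $i$ pairs of the coarsened chain and then jump to $z$. At most $2M$ points have moved, each by at most $M^{-26}T$. As in Fact 2.1,
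$$f_i(z)\le(1+\beta)(p+6M^{-25}T)+2M\mu\le p+3\beta T.$$
This proves (5).

Now $z-a$ is the sum of $y_k-x_k$ over $k\le i$, plus the signed jumps before $z$. Likewise, $p$ is the sum of $W(q_k)$ over $k\le i$, plus the lengths of these jumps. Since $q$ is straight and $W(q)\le4T$,
$$|z-a-\sigma p|\le\sum_k|y_k-x_k-\sigma W(q_k)|+2\ell\le2\operatorname{bend}(q)\le8\beta T.$$
Let $R(x)=x-a-\tau f_i(x)$. With (5), we obtain
$$|R(z)|\le8\beta T+|\sigma-\tau|\,p+3\beta T\le13\beta T.$$

Because $f_i$ is $1$-Lipschitz and $|\tau|\le1-\eta/2$, all integers $x,x'$ satisfy
$$\frac\eta2|x-x'|\le|R(x)-R(x')|\le2|x-x'|.\tag{6}$$
The coarse rounding of $z$ lies in $C$. By the right side of (6), the value of $|R|$ there is at most $14\beta T$. The center minimizes $|R|$ over $C$, so $|R(z_i)|\le14\beta T$. The left side of (6) now gives
$$|z-z_i|\le\frac2\eta\cdot27\beta T=54M^{-7}T\le M^{-6}T.$$
Since $z$ is on the fine grid, $z\in Z_i$. ∎

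## 7 Space Complexity: Proof of Theorem 4.2

We use the following lemma, proved in Section 9. Call a procedure *restoring* if it leaves a given array of registers as it found them, and its answer does not depend on their initial contents.

**Lemma 7.1.** *Consider a directed acyclic graph on $K\le M^{29}$ topologically numbered vertices. Its edge weights lie in $\{0,\dots,4M^{42}\}\cup\{\infty\}$ and are supplied by a subroutine. Suppose we have $K$ shared registers holding arbitrary nonnegative integers, and that the subroutine is restoring.*

*Then a restoring procedure computes the distance between any two given vertices. It uses $O(\log M)$ private bits, and $M^{O(1)}$ elementary steps, register operations and subroutine calls. Its own operations keep every register within $M^{O(1)}$ of its initial value.*

We divide the memory into three parts:

- $M^{29}$ shared registers, initially zero;
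- a stack with one frame for each level;
- a scratch area, whose contents are never needed across a recursive call.

**The graphs.** Each pass of Algorithm 1 is a shortest path problem. The graph has a source for $a$, a sink for $b$, and one layer for each of the $2M$ points of a chain. Edges join consecutive layers, and their weights are the rounded terms, measured in units of $\mu$. Finite weights are at most $4T/\mu=4M^{42}$.

We have $|C|\le6M^{26}+1$ and $|Z_i|\le2M^{27}+1$. So both kinds of graph have at most $M^{29}$ vertices, and Lemma 7.1 applies.

In the coarse graph, an edge weight requires at most one recursive call. The values $r_i(y)$ are distances in this graph. Hence a center $z_i$ can be found by two nested loops over $C$.

In a tube graph, we name a vertex by its layer and its offset from the center. Whenever an edge weight is requested, we recompute the one or two centers involved, and then make at most one recursive call. Thus at most two runs of Lemma 7.1 are active at each level at any time. By induction on the height, the computation of $A(q)$ is restoring.

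**The scratch area.** The endpoints of a child query lie within $4T\le16U(q)$ of $a$. So $U$ grows by a factor of at most $35\le M$ per level. Since $M^h\le nM$, all endpoints and scales that occur are at most $(nM)^{O(1)}$ in absolute value.

The same bound holds for the values of $A$, which are multiples of $M^{-73}$. Therefore all arithmetic, and the evaluation of step costs, fits in $O(\log n+\log M)$ bits.

**The stack.** A frame stores a constant number of items of the following kinds:

- the logarithm of a scale, which is $O(M^{30})$;
- the integer $\tau/\beta$, or the index of a child or a cut;
- a grid point, given by the number of grid steps from the rounding of $a$;
- a rounded cost in units of $\mu$, with the logarithm of its scale;
- the private bits of a run of Lemma 7.1.

Each item takes $O(\log M)$ bits. In particular, a running minimum over scales, slopes or centers is stored through the items that determine it, and comparisons are made in the scratch area.

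The query $(J,a,b)$ itself is not stored. When we need it, we reconstruct it in the scratch area by reading the stack from the root. A recursive call returns its value in the scratch area, and the caller immediately rounds it to an edge weight. The stack therefore takes $O(h\log M)=O(\log n+\log M)$ bits.

**The registers.** At most $2h$ runs of Lemma 7.1 are active at once. Each displaces a register by at most $M^{O(1)}$. Since $h\le M^{30}$, each register needs $O(\log M)$ bits. Together they take $O(M^{29}\log M)=O(M^{30})$ bits.

**Time.** A query makes $M^{O(1)}$ recursive calls and takes $(nM)^{O(1)}$ further time. The total is $M^{O(h)}(nM)^{O(1)}=(nM)^{O(1)}$.

**Producing a trajectory.** At a query $q$ of positive height, first find a scale and a pass that attain $\min_T\varphi_T(e_T)$. Then follow a shortest path in the graph of this pass. From each vertex, move to the first successor for which the edge weight plus the distance to the sink equals the current distance to the sink. When the edge represents a child query, trace that query recursively. This needs $O(\log M)$ further bits per frame and stays within the time bound.

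The traversal reaches one query $(\{i\},x_i,y_i)$ for each step $i$, in order. The chain chosen at $q$ has $A$-cost at most $e_T\le A(q)$. By induction and the triangle inequality,
$$\sum_{i=1}^{M^h}c_i(x_i,y_i)+\sum_{i=0}^{M^h}|y_i-x_{i+1}|\le A(q_0),$$
where now $y_0=a_0$ and $x_{M^h+1}=b_0$.

We output $a_0,y_1,\dots,y_{m-1},b_0$. By (C2), its cost is at most
$$\sum_{i=1}^m\big(c_i(x_i,y_i)+|y_{i-1}-x_i|\big)+|y_m-b_0|.$$
The padding steps and the remaining jumps cost at least $|y_m-b_0|$. So this trajectory costs at most $A(q_0)$. ∎

## 8 From Strings to Trajectories: Proof of Lemma 4.3

Let $m=|u|$, $G_i=\sum_{k\le i}g(u_k)$ and $H_j=\sum_{k\le j}g(v_k)$. Lay out $v$ on the real line, with $v_j$ occupying $[H_{j-1},H_j]$. State $x$ after step $i$ stands for the *location* $G_i+x$. Set $a_0=0$ and $b_0=H_{|v|}-G_m$.

Let $c_i(x,y)$ be the least cost of the following options.

- *Delete $u_i$*, at cost $g(u_i)+|(G_i+y)-(G_{i-1}+x)|$.
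- *Match $u_i$ with some $v_j$*, at cost $|G_{i-1}+x-H_{j-1}|+s(u_i,v_j)+|H_j-G_i-y|$.

Conditions (C2) and (C3) are immediate. The deletion cost is $g(u_i)+|g(u_i)+y-x|\ge|y-x|$. For a match, write
$$y-x=(G_i+y-H_j)+\big(g(v_j)-g(u_i)\big)+(H_{j-1}-G_{i-1}-x).$$
The middle term is at most $s(u_i,v_j)$ in absolute value. This proves (C1).

**From an alignment to a trajectory.** After step $i<m$, take the location $H_j$, where $j$ is the last index paired with one of $u_1,\dots,u_i$, or $j=0$ if there is none. After step $m$, take $H_{|v|}$. At each step, use the option given by the alignment. The absolute values then add up to the cost of the unpaired letters of $v$. So the trajectory costs at most as much as the alignment.

**From a trajectory to an alignment.** At each step, find an option that attains $c_i$. If it matches $u_i$ with $v_j$, *keep* the pair $(i,j)$ when $j$ exceeds the last kept index, and *discard* it otherwise. The kept pairs form an alignment, and can be produced within the stated space.

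To bound its cost, view the trajectory as a walk on the line from $0$ to $H_{|v|}$. A match with $v_j$ moves from $H_{j-1}$ to $H_j$. Every other movement is a *slide*, and the trajectory pays its length.

Let $k_j$ be the number of matches with $v_j$, and let $\chi_j\in\{0,1\}$ be the number kept. A discarded match leaves $u_i$ unpaired, at cost $g(u_i)\le s(u_i,v_j)+g(v_j)$. The letter $v_j$ is unpaired if $\chi_j=0$. So it suffices to show that the slides have total length at least
$$\sum_j g(v_j)\,(k_j+1-2\chi_j).\tag{7}$$

Fix $j$ with $g(v_j)>0$, and a non-integer point of $(H_{j-1},H_j)$. Let $\alpha^+$ and $\alpha^-$ count the slides that cross this point forwards and backwards. The walk crosses it forwards once more than backwards, so $k_j+\alpha^+-\alpha^-=1$. Hence
$$\alpha^++\alpha^-=k_j-1+2\alpha^+.$$

If $\chi_j=1$, this is at least $k_j-1$, as required. If $\chi_j=0$, we need $\alpha^+\ge1$. This is clear when $k_j=0$. When $k_j>0$, the first match with $v_j$ was discarded, so an earlier match used a larger index. The walk had therefore already crossed the point forwards by a slide.

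Integrating over the points of each interval gives (7). ∎

## 9 Shortest Paths in Shared Memory: Proof of Lemma 7.1

We propagate register values along edges as in [CP25]. As in [CDK+26], we encode lengths multiplicatively and work modulo small primes. We give the details because our runs are nested, and different runs use different primes on the same registers.

Let $w(i,j)$ denote the edge weights, and treat infinite weights as missing edges. For vertices $i,j$, let
$$P_{ij}(X)=\sum_{\text{paths from }i\text{ to }j}X^{\text{weight of the path}},$$
with $P_{ii}=1$. The distance from $s$ to $t$ is the least exponent with a nonzero coefficient in $P_{st}$, or $\infty$ if there is none. The degree is below $N=4M^{71}$, and the coefficients are at most $2^K$.

A nonzero coefficient cannot be divisible by $K$ distinct odd primes. So it suffices to compute each coefficient modulo the first $K$ primes above $N+1$. By Chebyshev's bound, these primes are at most $M^{O(1)}$, and we can enumerate them by trial division. For such a prime $p$ and $0\le d<N$, the coefficient of $X^d$ is congruent to
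$$-\sum_{\omega\in\mathbb F_p^*}\omega^{-d}P_{st}(\omega).$$
The loops over $d$, $p$ and $\omega$, and the running sum, take $O(\log M)$ bits. It remains to evaluate $P_{st}(\omega)$ modulo $p$.

Assign a register $\rho_i$ to each vertex $i$. To *add $\alpha$* to a register $\rho$ means to perform
$$\rho\leftarrow p\lfloor\rho/p\rfloor+\big((\rho+\alpha)\bmod p\big).$$
This operation preserves $\lfloor\rho/p\rfloor$, and adding $-\alpha$ undoes it. So any sequence of these operations changes a register by less than $p$.

A *sweep* takes the vertices $j$ in increasing order. For each $i<j$, it calls the subroutine to obtain $w(i,j)$. If the weight is finite, it then adds $\omega^{w(i,j)}\rho_i$ to $\rho_j$. The calls are restoring, so they do not affect the sweep. If $\rho_i^0$ denote the contents at the start of the sweep, induction on $j$ shows that at the end
$$\rho_j\equiv\sum_i\rho_i^0\,P_{ij}(\omega)\pmod p.$$
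Performing the operations in reverse order with opposite signs restores all registers exactly.

Run a sweep, record $\rho_t\bmod p$, and undo the sweep. Then add $1$ to $\rho_s$, do the same again, and add $-1$ to $\rho_s$. The second recorded residue minus the first is $P_{st}(\omega)$ modulo $p$, whatever the initial contents were. The procedure is restoring and meets the stated bounds. ∎
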